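\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{te}{Theorem}[section]
\newtheorem{pr}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem{rem}[te]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Ree}{{}^2G_2}

\begin{document}
\title[Group actions and presentations of optimal size]
{Group actions, Ree groups, and presentations of optimal size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Basarab and M\"uller derive a presentation for a group from a transitive action on a set. For an action of degree $n$, it may contain about $n^2/2$ relations of their type (II). We show that $O(\log^3n/\log\log n)$ of these relations, on a suitable subset of the generators, always suffice, and that $O(\log^2n)$ relations suffice if their shape is unrestricted. Both bounds are best possible, and no hypothesis is made on the group or on the point stabiliser. Along the way we prove that, for the $2$-transitive action of the Ree group $\Ree(q)$ with $q$ large, the least number of Steinberg relations needed is exactly two.
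\end{abstract}

\maketitle

\section*{Introduction}

A group acting on a simply connected complex can be reconstructed from the stabilisers of vertices and edges, with one further relation for each orbit of $2$-cells; see Brown \cite{Brown}. Basarab and M\"uller \cite[Theorem~2.1]{BM} obtain a presentation of this kind from an arbitrary transitive action of a group $G$ on a set. Its generators are the point stabiliser $H$ and a symbol for each double coset of $H$. The relations of type (I) say how these symbols conjugate two-point stabilisers, and the relations of type (II) correspond to the orbits on triples of points. The latter are numerous: a regular action of degree $n$ has $n(n-1)/2$ of them. In the examples of \cite{BM}, many are removed by calculations special to the group at hand.

The present paper determines, up to a constant factor, how many are needed in the worst case. According to Theorem~\ref{Thm:Main}, for every transitive action of finite degree $n$ one can discard all but
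\[
O(\log^3n/\log\log n)
\]
of the new generators and of the relations of type (II), and still have a presentation of $G$. If relations of any shape may take the place of those of type (II), then $O(\log n)$ new generators and $O(\log^2n)$ such relations suffice. None of these bounds can be lowered.

The closest earlier results concern the case $H=1$, which goes back to a conjecture of Babai and Szemer\'edi \cite{BS}. By the work of Babai, Goodman, Kantor, Luks, and P\'alfy \cite{BGKLP}, together with \cite{HS} and \cite{Suz}, a group of order $n$ with no composition factor $\Ree(q)$ has a presentation of length $O(\log^3n)$, and the exponent $3$ is optimal. Guralnick, Kantor, Kassabov, and Lubotzky \cite{GKKL} found presentations of logarithmic length, with boundedly many relations, for the non-abelian finite simple groups other than $\Ree(q)$. These results are in terms of the order of $G$, which in our situation may be as large as $n!$, or infinite. Our bound depends on the degree alone, and even for $H=1$ it gains a factor $\log\log n$.

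To obtain a theorem without exceptions we have to treat the Ree groups. Hulpke, Kassabov, Seress, and Wilson \cite{HKSW} have announced that these groups have short presentations, and presentations with boundedly many generators and relations; priority for these statements is theirs. Their announcement describes a reduction of the Steinberg relations by algebraic geometry over rings with an endomorphism, and Section~\ref{Sec:Ree} works in the same setting. Their proof is reported in \cite{GKL} to be unpublished, and we make no use of it. We prove a sharper result, Theorem~\ref{Thm:Ree}: for large $q$, two Steinberg relations suffice, while one never does.

Several of our tools are borrowed. Deducing a rank one relation from three others is the method of \cite{Suz} and \cite{HS}. The spectral argument in Section~\ref{Subsec:ProofRee} is Garland's, in the form given by \.Zuk \cite{Zuk} and Oppenheim \cite{Opp}. Section~\ref{Sec:Short} follows the plan used in \cite[\S4]{GKKL} for the other groups of rank one, with a commutation argument modelled on Baumslag \cite{Bau} and Bieri and Strebel \cite{BiS}. Lemma~\ref{Lem:Cube} adapts the reachability lemma of \cite{BS} to cosets, and combines it with a tabulation device familiar from addition chains \cite{Pip}.

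\textit{Contents}
\begin{enumerate}
\item[\S1.] Relative presentations.
\item[\S2.] Presentations arising from actions of finite degree.
\item[\S3.] The Ree groups.
\item[\S4.] A short presentation for $\Ree(q)$.
\item[\S5.] Primitive actions.
\item[\S6.] Arbitrary transitive actions.
\end{enumerate}

\section{Relative presentations}

Throughout, $H$ is a subgroup of $G$, and $G$ acts from the right on $H\backslash G$. We write $h^g=g^{-1}hg$ and $H_g=H\cap gHg^{-1}$. Logarithms are to base $2$, and implied constants are absolute unless stated otherwise. If $n=(G:H)$ is finite and at least $2$, we put
\[
\ell=\log n,\qquad \psi(\ell)=\ell/\log(2\ell).
\]

\subsection{The presentation of Basarab and M\"uller}
Let $E=H\backslash G/H$, let $e=H$, and put $\bar f=f^{-1}$ for $f\in E$. Choose $\sigma(f)\in f$ such that $\sigma(e)=1$, $\sigma(\bar f)=\sigma(f)^{-1}$ if $f\ne\bar f$, and $\sigma(f)^2\in H$ if $f=\bar f$. Introduce symbols $x_f$, with the conventions $x_e=1$ and $x_{\bar f}=x_f^{-1}$ for $f\neq\bar f$. For each $g\in G$ fix a factorisation $g=h\sigma(f)h'$ with $h,h'\in H$, and put $\wh g=hx_fh'$. Finally, order $E\setminus\{e\}$ totally, and let $Q_{f,f'}\ni1$ be a set of representatives for $H_{\sigma(f)}\backslash H/H_{\sigma(f')}$, chosen as in \cite{BM}. By \cite[Theorem~2.1]{BM}, $G$ is generated by $H$ and the $x_f$ subject to
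\begin{align}
hx_f&=x_fh^{\sigma(f)} &&(f\ne e,\ h\in H_{\sigma(f)}),\tag{I}\\
x_fhx_{f'}&=\wh g &&(f,f'\ne e,\ \bar f\le f',\ h\in Q_{\bar f,f'},\ g=\sigma(f)h\sigma(f')).\tag{II}
\end{align}

\begin{de}
A \emph{subpresentation} consists of $H$, some of the $x_f$, the relations (I) for these $x_f$, and some relations (II) involving only these $x_f$.
\end{de}

\subsection{Programs}
Let $Y$ be a finite set of letters, each $y\in Y$ having a value $\bar y\in G$. Then every element of the free product $H*F(Y)$ has a value in $G$. A \emph{program} of length $c$ is a sequence $w_1,\dots,w_c$ in $H*F(Y)$ in which each term has the form $u^{\pm1}v^{\pm1}$, where each of $u,v$ is an earlier term, a letter, or an element of $H$. The elements of $H$ so used are the \emph{constants} of the program.

\begin{de}
A \emph{relative presentation of size $(d,r,c)$} for $(G,H)$ consists of a set $Y$ of at most $d$ letters, a program of length at most $c$ with at most $r$ constants, and a set of at most $r$ of its terms, called \emph{relators}. We require that evaluation identifies $G$ with the quotient of $H*F(Y)$ by the relators and the \emph{type} (I) \emph{relations}
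\[
hy=yh^{\bar y}\qquad(y\in Y,\ h\in H_{\bar y}).
\]
\end{de}

For $H=1$ this is an ordinary presentation, with a program computing its relators.

\begin{lem}\label{Lem:Triang}
If $(G,H)$ has a relative presentation of size $(d,r,c)$, then $G$ is defined by a subpresentation with at most $d+c$ generators $x_f$ and at most $d+2c$ relations of type {\rm(II)}.
\end{lem}

\begin{proof}
Keep the $x_f$ for which $f$ contains the value of a letter or of a term. Whenever such an $f$ equals $\bar f$, keep the type (II) relation $x_f^2=\sigma(f)^2$. Modulo these relations and (I), for $g$ in $H$, in a retained double coset, or in the inverse of one, $\wh g$ is independent of the factorisation of $g$, and
\[
\wh{hgh'}=h\,\wh g\,h'\quad(h,h'\in H),\qquad \wh{g^{-1}}=\wh g^{\,-1}.
\]
Hence a relation $\wh{g_1}\,\wh{g_2}=\wh{g_1g_2}$ holds automatically if $g_1$ or $g_2$ lies in $H$. Otherwise it is equivalent to a single relation (II); here we replace $(g_1,g_2)$ by $(g_2^{-1},g_1^{-1})$ if this is needed to achieve $\bar f\le f'$. Keep this relation for each step of the program, and let $\Gamma$ be the resulting group.

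Map $H*F(Y)$ to $\Gamma$ by the identity on $H$ and by $y\mapsto\wh{\bar y}$. This respects the type (I) relations and, by induction, sends a term with value $g$ to $\wh g$. So it is surjective and kills the relators. It therefore induces a surjection $G\to\Gamma$, whose composite with the natural map $\Gamma\to G$ is the identity.
\end{proof}

\begin{lem}\label{Lem:Cube}
Let $H=H_0\le\dots\le H_k=G$ with $2\le(G:H)<\infty$, and let $Y_1\subseteq\dots\subseteq Y_k$ be sets of letters with $H_i=\langle H,\overline{Y_i}\rangle$. There is a program of length $O(\ell^2)$, with $O(\ell)$ constants, having the following property. For any $i$ and any $g\in H_i$, an element of $H*F(Y_i)$ with value $g$ can be obtained by appending $O(\psi(\ell))$ terms and using one more constant.
\end{lem}

\begin{proof}
We construct elements $g_1,g_2,\dots$, and write $C_j$ for the set of subproducts of $g_j\cdots g_1$, so that $C_0=\{1\}$. Treat $i=1,\dots,k$ in turn, and suppose $C_j\subseteq H_i$. If $C_jHC_j^{-1}\ne H_i$, this set is not closed under right multiplication by $H\cup\overline{Y_i}^{\,\pm1}$, and we take for $g_{j+1}$ one such product lying outside it. It costs $O(j+1)$ steps and at most two constants, and $g_{j+1}C_jH\cap C_jH=\varnothing$. Thus $C_jH$ consists of $2^j$ cosets of $H$, so at most $\ell$ elements $g_j$ are ever constructed. At the end of stage $i$ we have $H_i=C_jHC_j^{-1}$, and only letters from $Y_i$ have been used.

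Now cut the sequence $g_1,g_2,\dots$ into consecutive blocks of length $b=\lceil\log 2\ell\rceil$, the last possibly shorter, and compute all subproducts within each block. This takes at most $\ell2^b=O(\ell^2)$ steps. An element of $C_j$ is a product of at most $\ell/b+1$ of these subproducts, involving only $g_1,\dots,g_j$.
\end{proof}

\subsection{Closed triangles}\label{Subsec:Closed}
Suppose that $G=\langle H,\tau\rangle$, where $\tau\notin H$ and $\tau^2\in H$. Let $\Gamma$ be generated by $H$ and a letter $x$ with value $\tau$, subject to the type (I) relations, to $x^2=\tau^2$, and possibly to further relations valid in $G$. Let $X$ be the graph on $H\backslash G$ with edges $\{Hg,H\tau g\}$, and define $\wt X$ on $H\backslash\Gamma$ in the same way, using $x$. Both graphs are connected.

If $H\tau h=H\tau h'$ with $h,h'\in H$, then $Hxh=Hxh'$ by the type (I) relations. Hence $\wt X\to X$ is a covering, and the kernel $K$ of $\Gamma\to G$ acts regularly on its fibres. Call a triangle of $X$ \emph{closed} if it lifts to a triangle of $\wt X$. We record three consequences.
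\begin{enumerate}
\item[(C1)] The set of closed triangles is $G$-invariant. If three faces of a tetrahedron in $X$ are closed, so is the fourth.
\item[(C2)] Each orbit of triangles contains one of the form $(H,H\tau,H\tau h\tau)$, where $\tau h\tau=h'\tau h''$ and $h,h',h''\in H$. Imposing the relation $xhx=h'xh''$ makes this orbit closed.
\item[(C3)] If $X$ becomes simply connected when its closed triangles are filled in, then $K=1$.
\end{enumerate}

\section{Presentations arising from actions of finite degree}

\subsection{The general result}

\begin{te}\label{Thm:Main}
There are absolute constants $C,c>0$ with the following properties. Let $G$ be any group acting transitively on $n$ points, where $2\le n<\infty$, let $H$ be a point stabiliser, and let $\ell=\log n$.
\begin{enumerate}
\item[(i)] $G$ is defined by a subpresentation with at most $C\ell^3/\log(2\ell)$ generators $x_f$ and relations of type {\rm(II)}.
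\item[(ii)] $G$ is generated by $H$ and at most $C\ell$ letters, subject to their type {\rm(I)} relations and at most $C\ell^2$ further relations.
\end{enumerate}
These bounds are best possible: for every sufficiently large power $n$ of $2$, each of them fails for some action of degree $n$ when $C$ is replaced by $c$.
\end{te}

The proof is completed in Section~\ref{Sec:General}. For $H=1$ the relations (I) are trivial and the relations (II) have length at most $3$, which gives the following.

\begin{co}
Every finite group of order $n\ge3$ has a presentation of total length $O(\log^3n/\log\log n)$.
\end{co}

\subsection{The $2$-transitive action of a Ree group}
Let $q\ge27$ be an odd power of $3$. The simple group $G=\Ree(q)$ is $2$-transitive on $q^3+1$ points, with point stabiliser $B=U\rtimes T$, where $|U|=q^3$ and $T\cong\F_q^\times$. An involution $\omega$ inverts $T$ and interchanges its two fixed points. The presentation of \cite[Corollary~2.2]{BM} is here Steinberg's presentation. It has generators $B$ and $x$, the relations
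\begin{equation}\label{Eq:ReeI}
x^2=1,\qquad t^x=t^{-1}\quad(t\in T),
\end{equation}
and one \emph{Steinberg relation}
\begin{equation}\label{Eq:ReeII}
xux=u'xtu''\qquad(\omega u\omega=u'\omega tu'',\ u',u''\in U,\ t\in T)
\end{equation}
for each of the $q^2+q+2$ orbits of $T$ on $U\setminus\{1\}$.

\begin{te}\label{Thm:Ree}
For all sufficiently large $q$, the group $\Ree(q)$ is generated by $B$ and $x$ subject to \eqref{Eq:ReeI} and two of the relations \eqref{Eq:ReeII}. A single relation \eqref{Eq:ReeII} never suffices.
\end{te}

From this we deduce the statement needed for Theorem~\ref{Thm:Main}; compare the announcement \cite{HKSW}.

\begin{co}\label{Cor:Ree}
The group $\Ree(q)$ has a presentation with $O(1)$ generators and relations, of total length $O(\log q)$.
\end{co}

{\footnotesize
\begin{rem}
Theorem~\ref{Thm:Main} depends on the classification of the finite simple groups; Theorem~\ref{Thm:Ree} and Corollary~\ref{Cor:Ree} do not. We have not computed the constants, nor the threshold for $q$ in Theorem~\ref{Thm:Ree}.
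\end{rem}}

\section{The Ree groups}\label{Sec:Ree}

\subsection{Coordinates}
Let $\K$ be a field of characteristic $3$ with an automorphism $\theta$ such that $a^{\theta^2}=a^3$ for all $a$. The ring $\Z[\theta]\cong\Z[\sqrt3]$ acts on $\K^\times$ by exponents, and $(\theta+2)(2-\theta)=1$. Let $U$ be the group $\K^3$ with multiplication
\[
(a,b,c)(a',b',c')=(a+a',\ b+b'+aa'^{\theta},\ c+c'+ab'-a'b-aa'^{\theta+1}).
\]
Then
\begin{equation}\label{Eq:Quot}
(a,b,c)(a',b',c')^{-1}=(a-a',\ b-b'-(a-a')a'^{\theta},\ c-c'+a'b-ab').
\end{equation}
An element $t$ of $T=\K^\times$ acts on $U$ by $(a,b,c)\mapsto(ta,t^{\theta+1}b,t^{\theta+2}c)$. Put
\begin{align*}
V_1&=a^\theta b^\theta-c^\theta+ab^2+bc-a^{2\theta+3},\\
V_2&=a^2b-ac+b^\theta-a^{\theta+3},\qquad N=aV_1+bV_2+c^2.
\end{align*}
We use Tits' description of the Ree groups, as proved in \cite{DW}. The function $N$ vanishes only at the identity $1$ of $U$. The map $\omega$ which interchanges $\infty$ with $1$, and is otherwise given by
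\[
\omega(a,b,c)=(-V_1/N,\,-V_2/N,\,-c/N),
\]
is an involution of $\{\infty\}\cup U$. For $\K=\F_q$, where $a^\theta=a^{\sqrt{3q}}$, the group $\Ree(q)$ is generated by $\omega$, $T$, and the right translations by $U$.

For $a\ne0$ define
\begin{align*}
g(a,s)&=s^{\theta+2}-(s+a)^{\theta+2}
=as^{\theta+1}-a^2s^\theta-a^\theta s^2+a^{\theta+1}s-a^{\theta+2},\\
[a,s,z]&=(a,\,-as^\theta,\,g(a,s)+z).
\end{align*}
Note that $g(a,s)\ne0$, since $\theta+2$ is a unit. Every element of $U$ with non-zero first coordinate is uniquely of the form $[a,s,z]$, and $t\in T$ sends it to $[ta,ts,t^{\theta+2}z]$. So its $T$-orbit is regular, and is determined by the \emph{invariants} $s/a$ and $z/a^{\theta+2}$.

\begin{lem}\label{Lem:Formulas}
\begin{enumerate}
\item[(i)] Let $\gamma(t)=(t,0,-t^{\theta+2})$. Then $\omega(0,0,t^{-\theta-2})=\gamma(t)$ for $t\neq0$, and $\gamma(s+a)\gamma(s)^{-1}=[a,s,0]$.
\item[(ii)] If $s\ne0$ and $c=g(a,s)$, then
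\[
\omega[a,s,0]=\big[\,((s+a)c^{\theta-2}+1)/s,\ -1/s,\ 0\,\big].
\]
\item[(iii)] Let $e_1,e_2\in\K^\times$ be distinct, let $a_i=e_i^\theta$, and let $s_1,s_2\in\K$. Put $\lambda=(s_1-s_2)/(e_2-e_1)$ and $r=s_2-e_1\lambda$. Then
\[
[a_2,s_2,0]\,[a_1,s_1,0]^{-1}=[a_2-a_1,\ r+a_1,\ \lambda\Phi],
\]
where
\[
\Phi=e_1a_2s_2^\theta-e_2a_1s_1^\theta
+e_1e_2\big((e_2-e_1)(e_1s_1+e_2s_2)+e_2^{\theta+2}-e_1^{\theta+2}\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Substitute in the definition of $\omega$ and in \eqref{Eq:Quot}.

(ii) Put $t=s+a$ and $w=a^2s^\theta+a^\theta t^2=s^{\theta+2}+s^{\theta+1}t+t^{\theta+2}$. Substitution gives $V_2=-sw$ and $V_1=-s^{\theta+1}w$, whence $N=c^2$. Thus $\omega[a,s,0]=(a',a's^{-\theta},-1/c)$, where $a'=s^{\theta+1}w/c^2$. From $c=s^{\theta+2}-t^{\theta+2}$ we get $tc^\theta+c^2=s^{\theta+2}w$, so $a'=(tc^{\theta-2}+1)/s$. Finally,
\[
g(a',-1/s)=-s^{-\theta-2}-(tc^{\theta-2}/s)^{\theta+2}
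=-\frac{c+t^{\theta+2}}{cs^{\theta+2}}=-\frac1c.
\]

(iii) We have $s_1=r+e_2\lambda$ and $s_2=r+e_1\lambda$. By \eqref{Eq:Quot}, the second coordinate of the quotient is $-(a_2-a_1)(r+a_1)^\theta$, and the third is
\[
g(a_2,s_2)-g(a_1,s_1)+a_1a_2(a_2-a_1)\lambda^\theta.
\]
From this we must subtract $g(a_2-a_1,r+a_1)=g(a_2,r)-g(a_1,r)$. Apply the identity
\[
g(a,r+y)-g(a,r)=y\big(a(r+y)^\theta+a^\theta(r-y)+a^{\theta+1}\big)+a(r-a)y^\theta
\]
with $(a,y)=(a_2,e_1\lambda)$ and $(a_1,e_2\lambda)$. Its last terms contribute $a_1a_2(a_1-a_2)\lambda^\theta$, which cancels the multiple of $\lambda^\theta$ above. What remains is $\lambda\Phi$, because $a_i^\theta=e_i^3$ and $(e_1+e_2)r-e_1e_2\lambda=e_1s_1+e_2s_2$.
\end{proof}

\subsection{A family of tetrahedra}
Let $G=\Ree(q)$. Let $\Gamma$ be generated by $B$ and $x$, subject to \eqref{Eq:ReeI} and one relation \eqref{Eq:ReeII}, chosen by (C2) so as to close the triangle $(\infty,1,(0,0,1))$. The graph $X$ of Section~\ref{Subsec:Closed} is now the complete graph on $\{\infty\}\cup U$. Put
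\[
D=\{u\in U\setminus\{1\}:\ (\infty,1,u)\text{ is closed}\}.
\]
This set is $T$-invariant, and $(\infty,u,v)$ is closed if and only if $vu^{-1}\in D$.

\begin{pr}\label{Prop:Dense}
There is an absolute constant $\delta>0$ such that $|D|\ge\delta q^3$ for all sufficiently large $q$.
\end{pr}

\begin{proof}
\emph{Step 1: circles.} Let $Z=\{(0,0,c):c\in\F_q\}$. Since $T$ is transitive on $Z\setminus\{1\}$, all triangles $(\infty,z,z')$ with $z,z'\in Z$ are closed. By (C1), so are all triangles in $\{\infty\}\cup Z$. (This set is a circle in the sense of \cite{HSV}.) Applying $\omega$ and Lemma~\ref{Lem:Formulas}(i), we see that $D$ contains every element $[a,s,0]$. Moreover,
\begin{equation}\label{Eq:Rule}
d_1,\ d_2,\ d_2d_1^{-1}\in D\quad\Longrightarrow\quad\omega(d_2)\,\omega(d_1)^{-1}\in D.
\end{equation}
Indeed, the face $(1,d_1,d_2)$ of the tetrahedron $(\infty,1,d_1,d_2)$ is closed, and so is its image under $\omega$.

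\emph{Step 2: a generic tetrahedron.} In this step and the next, $\K$ is the perfect closure of the rational function field over $\F_3$ in four variables, named $\eps,\eps^\theta,m,m^\theta$. The automorphism $\theta$ is given by $\eps\mapsto\eps^\theta\mapsto\eps^3$ and $m\mapsto m^\theta\mapsto m^3$. Put $e=\eps^\theta$, $a_1=1$, $a_2=\eps^3$, and
\[
s_1=-\frac1{1+\eps}\Big(m+\frac{m^\theta+\eps^3e^3-e}{e(e-1)}\Big),\qquad
s_2=\frac{m+\eps s_1}{e}.
\]
Let $d_i=[a_i,s_i,0]$. In Lemma~\ref{Lem:Formulas}(iii), with $e_1=1$ and $e_2=e$, we have
\[
\Phi=(es_2-\eps s_1)^\theta+e(e-1)(s_1+es_2)+\eps^3e^3-e=0.
\]
So $d_2d_1^{-1}$ is also of the form $[a,s,0]$.

\emph{Step 3: its fourth face.} We claim that $\omega(d_2)\omega(d_1)^{-1}$ has non-zero first coordinate, and that its invariants $I,J$ are such that $I,I^\theta,J,J^\theta$ are algebraically independent over $\F_3$.

Give $\eps$ and $\eps^\theta$ degree $0$, give $m$ degree $1/\sqrt3$, and give $m^\theta$ degree $1$. Then $-\deg$ extends to a valuation of $\K$, whose residue field is the perfect closure of $\F_3(\eps,\eps^\theta)$, and $\deg f^\theta=\sqrt3\deg f$. Write $f\sim f'$ if $\deg(f/f'-1)<0$.

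We have $\deg s_i=1$ and $s_2/s_1\sim\eps^{1-\theta}$. Hence $c_i=g(a_i,s_i)$ satisfies $c_i\sim a_is_i^{\theta+1}$, so that
\[
\deg c_i=1+\sqrt3,\qquad c_2/c_1\sim\eps^{3+(1-\theta)(1+\theta)}=\eps.
\]
By Lemma~\ref{Lem:Formulas}(ii), $\omega(d_i)=[a_i',-1/s_i,0]$, where $a_i'\sim c_i^{\theta-2}$ has degree $1-\sqrt3>-1$. The element $1/a_1'$ of $T$ takes $\omega(d_1)$ and $\omega(d_2)$ to $[1,y_1,0]$ and $[\eta^\theta,y_2,0]$, where
\[
\eta^\theta=a_2'/a_1'\sim\eps^{\theta-2},\qquad y_i=-1/(a_1's_i).
\]
The $y_i$ are distinct, and have degree $\sqrt3-2<0$.

Apply Lemma~\ref{Lem:Formulas}(iii) to these two elements. Since $\deg(\eta-1)=0$, we find that $\lambda\ne0$, that $\lambda$ and $r$ have negative degree, and that $\Phi$ differs from $\eta(\eta^{\theta+2}-1)$ by terms of negative degree. As $(\eta^{\theta+2})^\theta\sim\eps^{-1}$, it follows that $\deg\Phi=0$. Therefore
\[
I=\frac{r+1}{\eta^\theta-1}\sim\frac1{\eps^{\theta-2}-1},\qquad
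J=\frac{\lambda\Phi}{(\eta^\theta-1)^{\theta+2}}\ne0,\qquad\deg J<0.
\]
Since $\theta-2$ is a unit of $\Z[\theta]$, the residues of $I$ and $I^\theta$ generate $\F_3(\eps,\eps^\theta)$, and so are algebraically independent. Thus a non-zero polynomial in $I,I^\theta$ over $\F_3$ has degree $0$. The monomials $J^i(J^\theta)^j$ have the pairwise distinct degrees $(i+j\sqrt3)\deg J$. The claim follows.

\emph{Step 4: specialisation.} For some $k$, the finitely many elements used in Steps~2 and~3 lie in $\F_3(\xi,\xi^\theta,\mu,\mu^\theta)$, where $\xi^{\theta^k}=\eps$ and $\mu^{\theta^k}=m$. Since $\K$ has transcendence degree $4$, each of $\xi$ and $\mu$ is a root of a non-zero polynomial over $\F_3[I,I^\theta,J,J^\theta]$; fix two such polynomials. Choose a non-zero $f\in\F_3[\xi,\xi^\theta,\mu,\mu^\theta]$ such that their leading coefficients, and all non-zero elements used in Steps~2 and~3, are units of the $\theta$-stable ring
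\[
R=\F_3[\xi,\xi^\theta,\mu,\mu^\theta,1/f,1/f^\theta].
\]
None of these choices depends on $q$.

A pair $(\xi_0,\mu_0)\in\F_q^2$ with $f(\xi_0,\xi_0^\theta,\mu_0,\mu_0^\theta)\ne0$ defines a homomorphism $\phi:R\to\F_q$ commuting with $\theta$. For large $q$, the polynomial $f(X,X^{\sqrt{3q}},Y,Y^{\sqrt{3q}})$ is non-zero and has degree $O(\sqrt q)$. So it has $O(q^{3/2})$ zeros in $\F_q^2$, and there are at least $q^2/2$ homomorphisms $\phi$.

For each of them, Steps~1 and~2 show that $\phi(d_1)$ and $\phi(d_2)$ satisfy the hypothesis of \eqref{Eq:Rule}. Hence $D$ contains the $T$-orbit with invariants $\phi(I),\phi(J)$. By the two polynomial equations, these invariants leave only boundedly many possibilities for $(\xi_0,\mu_0)$. So the number of regular $T$-orbits in $D$ is at least a positive constant times $q^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Ree}}\label{Subsec:ProofRee}
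Let $U_i$ be the subgroup of $U$ on which the first $i-1$ coordinates vanish. Then $U=U_1>U_2>U_3>U_4=1$ is a central series, and $t\in T$ acts on $U_i/U_{i+1}\cong\F_q$ as multiplication by $t^{\chi_i}$, where
\[
\chi_1=1,\qquad\chi_2=\theta+1,\qquad\chi_3=\theta+2.
\]
Each map $t\mapsto t^{\chi_i}$ has kernel of order at most $2$. Consequently, \emph{a complex representation of $B$ which is non-trivial on $U$ has degree at least $(q-1)/2$}: its restriction to the last $U_i$ acting non-trivially contains a whole $T$-orbit of non-trivial linear characters.

We first bound the kernel $K$ of $\Gamma\to G$, for $\Gamma$ as in Proposition~\ref{Prop:Dense}. The graph $\wt X$ is regular of valency $q^3$. The graph induced on the neighbours of a vertex $v$, called its link, is isomorphic to the graph on $U$ in which $u$ and $u'$ are adjacent when $u'u^{-1}\in D$. The latter graph is $B$-invariant. So an eigenvalue $\nu$ of its adjacency matrix on the functions of sum zero has multiplicity at least $(q-1)/2$, and the trace of the square of that matrix gives $\nu^2(q-1)/2\le q^3|D|$. Hence, for large $q$,
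\[
|\nu|/|D|\le\kappa:=\big(2/(\delta(q-1))\big)^{1/2}\le\delta/4 .
\]

Let $M$ be the self-adjoint operator on the real square-summable functions on $\wt X$ which averages over neighbours. Every edge of $\wt X$ lies in exactly $|D|$ triangles. Summing over the ordered edges $(y,z)$ of the links, we obtain
\begin{align*}
\langle Mf,f\rangle&=\sum_v\frac1{q^3|D|}\sum_{(y,z)\in\operatorname{link}(v)}f(y)f(z)\\
&\le\sum_v\big((1-\kappa)(Mf)(v)^2+\kappa\,M(f^2)(v)\big)
=(1-\kappa)\|Mf\|^2+\kappa\|f\|^2.
\end{align*}
Thus every point $s$ of the spectrum of $M$ satisfies $s\le(1-\kappa)s^2+\kappa$, so that $s=1$ or $s\le\kappa/(1-\kappa)\le\delta/2$. Since $\wt X$ is connected, $\ker(M-1)$ consists of the square-summable constant functions. Let $\Pi$ be the orthogonal projection onto it, and let $f$ be the indicator function of the neighbours of a vertex. Then
\[
\delta q^3\le|D|=\langle Mf,f\rangle\le\|\Pi f\|^2+\delta q^3/2.
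\]
So $\Pi\ne0$, the graph $\wt X$ is finite, and $\|\Pi f\|^2=q^6/|\wt X|$. It follows that $|K|\le2/\delta$.

The centraliser $L$ of $K$ is therefore a normal subgroup of bounded index in $\Gamma$, and for large $q$ it maps onto $G$. The Schur multiplier of $G$ is trivial \cite{AG}, so $[L,L]\cong G$ and $\Gamma=[L,L]\times K$. The projection $\Gamma\to K$ kills $U$, by the italicised statement applied to the regular representation of $K$. Our relation \eqref{Eq:ReeII} then shows that $x$ has the same image as an element of $T$. Hence $K$ is a quotient of the cyclic group $T$, on which $x$ acts both trivially and by inversion, and so $|K|\le2$. If $K\ne1$, then some relation \eqref{Eq:ReeII} fails in $\Gamma$, and imposing it yields $G$.

Finally, suppose that only one relation $xux=u'xtu''$ is imposed. Send $U$ to $1$, map $T$ to $\{\pm1\}$ by the quadratic character, and give $x$ the same image as $t$. This defines a surjection onto $\{\pm1\}$, so the group presented is not $G$.\qed

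\section{A short presentation for $\Ree(q)$}\label{Sec:Short}

\subsection{A lemma on a lattice}
Identify $\theta$ with $\sqrt3$. Let $\mathbf e_1,\dots,\mathbf e_4$ be the standard basis vectors, and let
\[
A=\Big\{\sum_{i=1}^4\lambda_i\mathbf e_i:\ \lambda_i\in\tfrac12\Z[\theta],\ \sum_i\lambda_i=0\Big\}\cong\Z^6.
\]
For $\chi\in\{\chi_1,\chi_2,\chi_3\}$ we have $\chi^{-1}\in\frac12\Z[\theta]$. A \emph{$\chi$-pair} is a subset $\{\kappa(\mathbf e_j-\mathbf e_i),\kappa(\mathbf e_k-\mathbf e_i)\}$ of $A$, where $i,j,k$ are distinct and $\kappa\in\{\chi^{-1},\theta\chi^{-1}\}$.

\begin{lem}\label{Lem:Lattice}
There is a finite set $A_0\subset A$ with the following property. Let $\chi,\chi'\in\{\chi_1,\chi_2,\chi_3\}$ and $A_0\subseteq W\subseteq A$. Suppose that $W$ contains $g$ whenever it contains $g+P$ for some $\chi$-pair $P$, or $g-P$ for some $\chi'$-pair $P$. Then $W=A$.
\end{lem}

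\begin{proof}
We first show that a non-zero homomorphism $v:A\to\R$ is negative on both members of some $\chi$-pair, or positive on both members of some $\chi'$-pair. Suppose not. Write $v(\sum\lambda_i\mathbf e_i)=\sum v_i(\lambda_i)$ with $\Q$-linear maps $v_i:\Q(\theta)\to\R$, and let $\mathbf v(\kappa)$ be the class of $\sum v_i(\kappa)\mathbf e_i$ in $\R^4/\R(1,1,1,1)$. If none of four real numbers is strictly greater than two of the others, then the three largest are equal; similarly for ``smaller''. Hence each of
\[
w_1=-\mathbf v(\chi^{-1}),\quad w_2=-\mathbf v(\theta\chi^{-1}),\quad
w_3=\mathbf v(\chi'^{-1}),\quad w_4=\mathbf v(\theta\chi'^{-1})
\]
has the form $w_i=y_i\mathbf e_{j(i)}$ with $y_i\ge0$. Let $\chi=a+b\theta$ and $\chi'=a'+b'\theta$. Computing $\mathbf v(1)$ and $\mathbf v(\theta)$ in two ways gives
\[
aw_1+bw_2+a'w_3+b'w_4=0=3bw_1+aw_2+3b'w_3+a'w_4.
\]
The sum of these two relations has positive coefficients, and the $w_i$ are not all zero, since $v\ne0$. Up to scalars, the only relation among the classes of the $\mathbf e_j$ is that their sum is zero. So all $y_i$ are positive, and the $j(i)$ are distinct. The two relations now give $ay_1=by_2$ and $3by_1=ay_2$. Thus $a^2=3b^2$, which is false.

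Give $A\otimes_\Z\R$ a Euclidean norm. By compactness of the unit sphere, there is $c>0$ such that every $g$ satisfies $\langle g,p\rangle\le-c\|g\|$ for both members $p$ of some $\chi$-pair, or of the negative of some $\chi'$-pair. Outside a fixed ball, this implies $\|g+p\|<\|g\|$ for both $p$. Let $A_0$ be the part of $A$ inside that ball, and use induction on $\|g\|$.
\end{proof}

\subsection{A presentation for an extension of $B$}
Let $q=3^k$, and let $\zeta$ generate $T=\F_q^\times$. The group $T_0$ of squares has odd order, and $T=T_0\times\{\pm1\}$. So $\Z[\theta,\frac12]$ acts on $T_0$, and each $\chi_i$ acts invertibly. Choose signs so that the elements
\[
p_1=1,\qquad p_2=\pm\zeta,\qquad p_3=\pm(\zeta+1),\qquad p_4=\pm(\zeta-1)
\]
lie in $T_0$, and define $\pi:A\to T_0$ by $\pi(\sum\lambda_i\mathbf e_i)=\prod p_i^{\lambda_i}$. Any three of the $p_i$ have sum zero for a suitable choice of signs. Therefore every $\chi$-pair $\{\alpha,\beta\}$ satisfies an equation
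\begin{equation}\label{Eq:Tri}
1=\pm\pi(\alpha)^\chi\pm\pi(\beta)^\chi.
\end{equation}
Put $h=\mathbf e_2-\mathbf e_1$. Then $\zeta_j=\pi(h)^{\chi_j}$ generates $T_0$, so $\F_q=\F_3[\zeta_j]$.

Assume that $q$ is large, and fix two relations \eqref{Eq:ReeII} as in Theorem~\ref{Thm:Ree}. Extend $\pi$ to a surjection from $\wh A=A\times\Z^3$ to $T$, sending the new basis elements to $-1$ and to the two elements $t$ occurring in those relations. Let $\wh A$ act on $U$ through $\pi$.

\begin{pr}\label{Prop:Borel}
The group $U\rtimes\wh A$ has a presentation with $O(1)$ generators and relations, of length $O(\log q)$. Its generators include a basis of $\wh A$ containing the three new elements, and every element of $U$ is a word of length $O(\log q)$ in its generators.
\end{pr}

\begin{proof}
As generators take a fixed basis of $A$, the three new elements, and
\[
u_1=(1,0,0),\qquad u_2=(0,1,0),\qquad u_3=(0,0,1).
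\]
For a polynomial $f=\sum_{i=0}^kf_iX^i$ with $f_i\in\{0,\pm1\}$, the word
\[
u_j[f]=\prod_{i=0}^k(u_j^{f_i})^{h^i}=u_j^{f_0}h^{-1}u_j^{f_1}h^{-1}\cdots u_j^{f_k}h^k
\]
has length $O(k)$. Every element of $U_j$ is the value of a \emph{standard word} $u_j[f^{(j)}]\cdots u_3[f^{(3)}]$.

We impose the relations making the basis of $\wh A$ commute. For $j=1,2,3$, each of the following words has its value in $U_{j+1}$, and we equate it with a standard word for that element of $U_{j+1}$:
\begin{enumerate}
\item[(a)] $u_j^{-1}(u_j^\alpha)^{\pm1}(u_j^\beta)^{\pm1}$, for each $\chi_j$-pair $\{\alpha,\beta\}$, with the signs of \eqref{Eq:Tri};
\item[(b)] the commutator of $u_i^g$ and $u_j$, for $i\le j$ and $g\in A_0$;
\item[(c)] $u_j^3$, and $u_j[f]$ for the minimal polynomial $f$ of $\zeta_j$;
\item[(d)] $u_j^g\,u_j[f]^{-1}$, for each basis element $g$ of $\wh A$ and its inverse, where $f$ is chosen so that $f(\zeta_j)=\pi(g)^{\chi_j}$.
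\end{enumerate}
These are $O(1)$ relations, each of length $O(k)$.

In the group they define, let $\wt U_j$ be generated by all $u_i^g$ with $i\ge j$ and $g\in A$, so that $\wt U_4=1$. We show, for $j=3,2,1$ in turn, that $\wt U_j/\wt U_{j+1}$ is central in $\wt U_1/\wt U_{j+1}$ and has order at most $q$. By the previous case, $\wt U_{j+1}$ is normalised by $\wt U_1$ and by $A$, and we work modulo this subgroup.

We prove by descending induction on $i\le j$ that $\wt U_i$ centralises $\wt U_j$; the corresponding statement for $i=j+1$ is trivial. Let $W$ be the set of $g\in A$ for which $u_i^g$ commutes with $u_j$. By (b), $A_0\subseteq W$. If $\{\alpha,\beta\}$ is a $\chi_i$-pair, then (a) shows that $u_i^g$ lies in the group generated by $u_i^{g+\alpha}$, $u_i^{g+\beta}$, and $\wt U_{i+1}$. So $g+\alpha,g+\beta\in W$ implies $g\in W$. If $\{\alpha,\beta\}$ is a $\chi_j$-pair and $g-\alpha,g-\beta\in W$, then $u_i^g$ commutes with $u_j^\alpha$ and $u_j^\beta$, and hence with $u_j$ by (a). Lemma~\ref{Lem:Lattice} gives $W=A$, and conjugation by $A$ completes the induction step.

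In particular, $\wt U_j/\wt U_{j+1}$ is abelian. By (c) and (d), it is a cyclic module over $\F_3[h]$, annihilated by a polynomial of degree $k$. So it has order at most $q$.

Thus $|\wt U_1|\le q^3$, and $\wt U_1$ maps isomorphically onto $U$. By (d) it is normal, and the quotient by it is $\wh A$. The proposition follows.
\end{proof}

\subsection{Proof of Corollary~\ref{Cor:Ree}}
We may assume that $q$ is large. Add to the presentation of Proposition~\ref{Prop:Borel} a generator $x$, the relations $x^2=1$ and $g^x=g^{-1}$ for the basis elements $g$ of $\wh A$, and the two chosen relations \eqref{Eq:ReeII}. In the latter, each $t$ is replaced by the corresponding basis element, and the elements of $U$ by standard words.

The kernel of $\pi$ is centralised by $U$ and $\wh A$, and inverted by $x$. So its image $K_0$ in the new group is normal, and by Theorem~\ref{Thm:Ree} the quotient by $K_0$ is $G$. In the relation $xux=u'xtu''$, the left-hand side and the factors $u',t,u''$ centralise $K_0$, and hence so does $x$. We have therefore presented a central extension of $G$.

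Next we show that $T\subseteq(UU^\omega U)^2$ in $G$. The set $\omega T\cap UU^\omega U$ is non-empty and invariant under conjugation by $T$, so it is a union of cosets of $T_0$. If it were a single coset $wT_0$, then $UT_0\cup UwT_0U$ would be a subgroup of index $2$ in $G$. So $\omega T\subseteq UU^\omega U$, and the assertion follows.

We may thus add, for each basis element of $\wh A$, a relation of length $O(\log q)$, valid in $G$, which expresses it as a word in $U$ and $U^x$. The group is now generated by $U$ and $U^x$, by \eqref{Eq:ReeII}, and it is perfect because $U=[U,T]$. It is still a central extension of $G$. As the Schur multiplier of $G$ is trivial, it is $G$.\qed

\section{Primitive actions}

\subsection{Simple groups}

\begin{lem}\label{Lem:Small}
Let $Q\neq1$ be a finite group with at most $b$ composition factors, generated by a set $Y$ of at most $b$ elements. Then $Q$ has a presentation on $Y$ of size $(b,O(1),O(\log^2|Q|))$, with implied constants depending only on $b$.
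\end{lem}

\begin{proof}
By \cite[Theorem~A]{GKKL}, Corollary~\ref{Cor:Ree}, and the classification, every non-abelian finite simple group $S$ has a presentation with $O(1)$ generators and relations, of length $O(\log|S|)$. For a cyclic group $S$, repeated squaring computes the single relator in $O(\log|S|)$ steps.

Lift the generators of the composition factors to a generating set $Y'$ of $Q$. The usual presentation of an iterated extension equates each lifted relator, and each conjugate of a lower generator by a higher one, with a word in the generators of the appropriate term of the composition series. There are boundedly many such words, and each costs $O(\log^2|Q|)$ steps by Lemma~\ref{Lem:Cube} with $H=1$. The same lemma expresses $Y'$ in terms of $Y$, and $Y$ in terms of $Y'$, at that cost. Tietze transformations finish the proof.
\end{proof}

We shall use the following observation several times. Suppose that a group $N$ has an ordinary presentation on $Y$, and let $M\le N$. Adding relators which equate a set of generators of $M$ with words in $Y$ gives a relative presentation for $(N,M)$. Indeed, the group so defined is generated by $Y$, and hence is a quotient of $N$.

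\begin{lem}\label{Lem:Simple}
Let $S$ be the socle of an almost simple primitive group of degree $m$, and let $S_0$ be a point stabiliser in $S$. Then $S_0$ is generated by four elements, and $(S,S_0)$ has a relative presentation of size
\[
\big(O(\log m),\ O(\log^2m),\ O(\log^{5/2}m)\big).
\]
\end{lem}

\begin{proof}
The first assertion is a theorem of Burness, Liebeck, and Shalev \cite{BLS}. Since $S$ is $2$-generated, Lemmas~\ref{Lem:Small} and~\ref{Lem:Cube} and the observation above give a relative presentation of size $(O(1),O(1),O(\log^2|S|))$. This suffices whenever
\begin{equation}\label{Eq:SmallOrder}
\log|S|=O(\log^{5/4}m),
\end{equation}
and in particular for any finite list of groups.

\emph{Alternating groups.} Let $S=A_s$ with $s\ge7$. If $S_0$ is primitive on $s$ letters, then $2m\ge\lfloor(s+1)/2\rfloor!$ by Bochert's theorem. If it is transitive and preserves a partition into $b\ge2$ blocks of size $a\ge2$, then $m\ge(b!)^{a-1}\ge2^{s/4}$. In both cases $s=O(\log m)$, and \eqref{Eq:SmallOrder} holds.

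Otherwise, $S_0$ is the stabiliser of a $k$-subset with $k<s/2$. Join two $k$-subsets if they have $k-1$ letters in common. The group $S$ is transitive on the ordered edges of this graph, and has boundedly many orbits on its triangles. The graph is the $1$-skeleton of the hypersimplex, a convex polytope whose $2$-faces are triangles, so it becomes simply connected when its triangles are filled in. By (C2) and (C3), $(S,S_0)$ has a relative presentation of bounded size.

\emph{Groups of Lie type.} Let $S$ have (twisted) rank $r$ over $\F_q$. The permutation character has a non-trivial constituent of degree less than $m$, so the bounds of Landazuri and Seitz \cite{LS} give $r\log q=O(\log m)$. Since $\log|S|=O(r^2\log q)$, condition \eqref{Eq:SmallOrder} holds if $r\le8$.

Let $r>8$, and let $\wh S$ be the universal version of $S$. For $1\le i\le r$, let $X_i$ be the root subgroup of the $i$th fundamental root, and let $L_i$ be generated by $X_i$ and its opposite. By the Curtis--Tits theorem \cite[Theorem~2.9.3]{GLS}, $\wh S$ is the universal completion of the amalgam of the groups $L_i$ and $\langle L_i,L_j\rangle$. These have order $q^{O(1)}$ and boundedly many composition factors. Choose a generating set $Y_i$ of bounded size for each $L_i$, and apply Lemma~\ref{Lem:Small} to each $Y_i\cup Y_j$. We obtain a presentation of $\wh S$ of size $(O(r),O(r^2),O(r^2\log^2q))$.

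Every element of $\wh S$ is a product of $O(r^2)$ elements of the $L_i$. To see this, let $n_i\in L_i$ represent the $i$th fundamental reflection, and let $i_1,\dots,i_p$ be a reduced expression for the longest element of the Weyl group, so that $p=O(r^2)$. The unipotent radical of the Borel subgroup is
\[
X_{i_1}n_{i_1}\cdots X_{i_p}n_{i_p}(n_{i_1}\cdots n_{i_p})^{-1},
\]
and the Cartan subgroup is the product of its intersections with the $L_i$. The assertion now follows from the Bruhat decomposition.

By Lemma~\ref{Lem:Cube} applied to the $L_i$, any element of $\wh S$ can therefore be computed in $O(r^2\log^2q)=O(\log^2m)$ steps. It remains to kill at most two generators of the centre of $\wh S$, and to apply the observation to four generators of $S_0$.
\end{proof}

\subsection{Maximal subgroups of finite index}

\begin{pr}\label{Prop:Prim}
If $H$ is a maximal subgroup of finite index $n$ in $G$, then $(G,H)$ has a relative presentation of size $(O(\ell),O(\ell^2),O(\ell^2\psi(\ell)))$.
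\end{pr}

\begin{proof}
\emph{Reduction to a faithful action.} Let $Z$ be the kernel of the action, and take a relative presentation for $(G/Z,H/Z)$. Lift the values of the letters, and the constants, to $G$. Each relator then has a value in $Z$, and we multiply it by the inverse of that value. This adds one step and one constant for each relator. As $Z\le H_g$ for all $g$, the type (I) relations make $Z$ normal in the resulting group, and the quotient is $G/Z$. So that group is $G$. We may thus assume that $G$ is a primitive permutation group.

\emph{The socle.} Let $N=S^k$ be the socle of $G$, with $S$ simple and possibly abelian, and let $M=N\cap H$. Then $G=NH$ and $(N:M)=n$. By the O'Nan--Scott theorem \cite{LPS}, one of the following holds:
\begin{enumerate}
\item[(a)] $|N|\le n^2$;
\item[(b)] $M=S_0^k$ and $n=m^k$, with $S$, $S_0$, $m$ as in Lemma~\ref{Lem:Simple}.
\end{enumerate}
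We claim that $(N,M)$ has a relative presentation of size $(O(\ell),O(\ell^2),O(\ell^{5/2}))$.

In case (a), present each factor by Lemma~\ref{Lem:Small}, and add $O(k^2)$ commutators. Since $k\log|S|\le2\ell$, this presentation of $N$ has size $(O(\ell),O(\ell^2),O(\ell^2))$. As $|M|\le n$, the group $M$ has a generating set of at most $\ell$ elements. By Lemma~\ref{Lem:Cube}, these can all be computed in $O(\ell^2)$ steps, and the observation applies.

In case (b), take $k$ copies of the relative presentation of Lemma~\ref{Lem:Simple}. Each factor is generated by its $O(\log m)$ letters and four elements of its copy of $S_0$. Add the $O(k^2\log^2m)=O(\ell^2)$ commutators between these generators of different factors. The resulting group is generated by $k$ commuting quotients of $S$, and so is $N$. As $k\log^{5/2}m\le\ell^{5/2}$, the claim is proved.

\emph{From the socle to $G$.} A primitive group of degree $n$ is generated by $O(\log n)$ elements \cite{HRD}. Since $H/M\cong G/N$, there are $O(\ell)$ elements $h_j$ which generate $H$ together with $M$. Regard the relative presentation for $(N,M)$, with its set $Y$ of letters, as written over $H$. For all $j$ and all $y\in Y$, add a relator equating $h_j^{-1}yh_j$ with an element of $M*F(Y)$ of the same value. By Lemma~\ref{Lem:Cube} for $(N,M)$, these $O(\ell^2)$ relators need $O(\ell^2\psi(\ell))$ steps and $O(\ell^2)$ constants.

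Let $\Gamma$ be the group so defined. The type (I) relations over $H$ include those over $M$, so $\wt N=\langle M,Y\rangle\le\Gamma$ is a copy of $N$. This finite subgroup is normalised by $M$ and by the $h_j$. Hence $\Gamma=\wt NH$ has order at most $|N||H|/|M|=|G|$, and $\Gamma=G$.
\end{proof}

\section{Arbitrary transitive actions}\label{Sec:General}

\subsection{Chains of subgroups}

\begin{pr}\label{Prop:General}
If $2\le n=(G:H)<\infty$, then $(G,H)$ has a relative presentation of size $(O(\ell),O(\ell^2),O(\ell^2\psi(\ell)))$.
\end{pr}

\begin{proof}
Choose a chain $H=H_0<\dots<H_k=G$ in which each term is maximal in the next. Put $\ell_i=\log(H_i:H_{i-1})$, so that $\sum\ell_i=\ell$. Proposition~\ref{Prop:Prim} gives a relative presentation for each pair $(H_i,H_{i-1})$, on a set $Y_i'$ of $O(\ell_i)$ letters. Put $Y_0=\varnothing$ and $Y_i=Y_1'\cup\dots\cup Y_i'$. To rewrite the $i$th presentation over $H$, we must deal with its constants and with its type (I) relations.

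First, replace each of its $O(\ell_i^2)$ constants by an element of $H*F(Y_{i-1})$ with the same value.

Secondly, let $y\in Y_i'$ have value $g$, and write $L=H_{i-1}$. Then
\[
(L_g:H_g)\le(L:H)^2\le n^2,
\]
so $L_g$ is generated by $H_g$ and at most $2\ell$ further elements $a$. For each of these, add the relation $ay=ya^g$, with $a$ and $a^g$ replaced by elements of $H*F(Y_{i-1})$. The elements $a\in L_g$ for which this relation holds form a subgroup. So the added relations, together with the type (I) relations over $H$, imply the type (I) relations over $L$.

By induction on $i$, the letters and relators of the first $i$ stages form a relative presentation for $(H_i,H)$. Altogether there are $O(\ell)$ letters. The number of relators, and the number of elements that had to be replaced, are both
\[
O\Big(\sum_i\ell_i^2+\ell\sum_i\ell_i\Big)=O(\ell^2).
\]
A single application of Lemma~\ref{Lem:Cube} to the whole chain computes all the replacements in $O(\ell^2\psi(\ell))$ steps, with $O(\ell^2)$ constants. The programs of the individual stages contribute a further $O(\sum\ell_i^2\psi(\ell_i))=O(\ell^2\psi(\ell))$ steps.
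\end{proof}

\subsection{Proof of Theorem~\ref{Thm:Main}}
Part (ii) is contained in Proposition~\ref{Prop:General}. Part (i) follows from that proposition and Lemma~\ref{Lem:Triang}.

For the lower bounds, let $n=2^\ell$ and consider regular actions, for which the type (I) relations are trivial. The elementary abelian group of order $n$ needs $\ell$ generators. Its Schur multiplier has rank $\ell(\ell-1)/2$, so it needs at least $\ell(\ell+1)/2$ relations. Thus (ii) is best possible.

For (i) we count, as in \cite{BGKLP}. Suppose that every group of order $n$ is defined by a subpresentation with at most $t$ relations of type (II). These have length at most $3$, and every generator occurs in one of them, since the group is finite. So there are at most $(3t+1)(6t+1)^{3t}$ groups of order $n$. By Higman \cite{Hig}, there are at least $2^{2\ell^2(\ell-6)/27}$. Hence $t>c\,\ell^3/\log(2\ell)$ for a suitable $c>0$ and all large $\ell$.\qed

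\end{document}
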